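\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\diff}{\mathrm d}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\ind}{\mathrm{ind}}

\begin{document}

\title[Homoclinic orbits of generic geodesic flows]{Poincar\'e's Homoclinic Conjecture and Generic Positive Entropy for Geodesic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, on a closed manifold with finite fundamental group, all but finitely many hyperbolic closed geodesics of a $C^\infty$-generic Riemannian metric have transverse homoclinic orbits. On every closed manifold that is not aspherical, we show that the metrics whose geodesic flow has a horseshoe, and hence exponentially many closed orbits, are $C^\infty$-open and dense. It follows that positive topological entropy is $C^\infty$-generic on every closed manifold of dimension at least two, except possibly on aspherical manifolds whose fundamental group has intermediate growth.
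\end{abstract}

\maketitle

\begin{quote}
\begin{footnotesize}
\tableofcontents
\end{footnotesize}
\end{quote}

\section{Introduction}

How many periodic orbits does a Lagrangian system on a closed configuration space have? For a time-periodic Tonelli Lagrangian with global flow there are always infinitely many. This is the Lagrangian Conley conjecture, proved by Mazzucchelli \cite{Maz} after work of Long \cite{Lo} and Lu \cite{Lu}. The model for that proof is the study by Bangert and Klingenberg \cite{BK} of the corresponding problem at fixed energy, namely the closed geodesics problem. In both settings Morse theory detects far fewer orbits than a typical system should have. The expected source of periodic orbits is the one discovered by Poincar\'e \cite{Po}: a transverse homoclinic orbit gives rise to a horseshoe, and with it to positive topological entropy and to exponentially many periodic orbits. Poincar\'e's conjecture, in its modern formulation, is that the hyperbolic periodic orbits of a generic conservative system have such homoclinic orbits.

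For diffeomorphisms, Takens \cite{Ta} proved this conjecture in the $C^1$ topology. In the $C^\infty$ topology the known results rest on the topology of surfaces, see Le Calvez and Sambarino \cite{LS}, Zhang \cite{Zh} and the references there. For geodesic flows there is the further difficulty that a change of metric is never local in phase space. On the $2$-sphere, horseshoes were shown to be $C^2$-dense by Contreras and Paternain \cite{CP}, and $C^\infty$-dense in positive curvature by Knieper and Weiss \cite{KW}. Contreras and Oliveira \cite{CO} proved Poincar\'e's conjecture for geodesic flows of all closed surfaces.

In arbitrary dimension, the main result is due to Contreras \cite{Co}: on every closed manifold, the metrics with a horseshoe are dense in the $C^2$ topology. His proof gives a $C^\infty$-small perturbation when there is a non-hyperbolic closed geodesic. When all closed geodesics are hyperbolic it relies on a Franks lemma, a tool that is specific to the $C^2$ topology. Contreras and Mazzucchelli \cite{CM} obtained a horseshoe by a $C^\infty$-small perturbation when there is a closed geodesic that is minimal in the sense of Aubry--Mather theory, which requires a positive first Betti number. To our knowledge, the $C^\infty$-density of positive entropy has remained open on every sphere of dimension at least three. We refer to \cite{CGGM} for a recent survey of the relations between Morse theory and entropy.

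\subsection{Main results}
Throughout the paper, $M$ is a closed connected manifold of dimension at least two, and the space of its smooth Riemannian metrics has the $C^\infty$ topology. Closed geodesics are prime, unless we speak of iterates. Our first result is Poincar\'e's conjecture, up to finitely many orbits, for manifolds with finite fundamental group.

\begin{thm}\label{t:Poincare}
If $\pi_1(M)$ is finite, there is a residual set of metrics on $M$ for which all but finitely many hyperbolic closed geodesics have a transverse homoclinic orbit.
\end{thm}

We say that a metric \textbf{has a horseshoe} when one of its closed geodesics is hyperbolic and has a transverse homoclinic orbit. This is a $C^2$-open condition. It implies that the geodesic flow has positive topological entropy, and that the number $P(L)$ of closed geodesics of length at most $L$ satisfies
\[ \liminf_{L\to\infty} \frac{\log P(L)}{L}>0, \]
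see \cite{KH}. Recall that $M$ is \textbf{aspherical} when its universal cover is contractible.

\begin{thm}\label{t:horseshoe}
If $M$ is not aspherical, the metrics that have a horseshoe form an open and dense set. The same is true if $M$ is aspherical and $\pi_1(M)$ either contains $\Z^2$ or is word-hyperbolic.
\end{thm}

In particular, the generic metrics of theorem~\ref{t:Poincare} have infinitely many hyperbolic closed geodesics. The manifolds left out by theorem~\ref{t:horseshoe} can almost all be recovered if one only asks for positive entropy.

\begin{cor}\label{c:entropy}
Assume that $M$ is not an aspherical manifold whose fundamental group has intermediate growth. Then the geodesic flow has positive topological entropy for an open and dense set of metrics on $M$.
\end{cor}

We know of no closed aspherical manifold whose fundamental group has intermediate growth, but our arguments do not cover this case. Nor do we know whether the finitely many exceptions in theorem~\ref{t:Poincare} can occur.

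Theorem~\ref{t:Poincare}, and theorem~\ref{t:horseshoe} for simply connected manifolds, come from the following statement. It involves no genericity assumption.

\begin{thm}\label{t:long}
Let $\pi_1(M)$ be finite, and let $g_*$ be a metric on $M$. There exists $\ell_*>0$ with the following property. If $x$ is a hyperbolic closed geodesic of length greater than $\ell_*$ for a metric $g\leq g_*$, then there are metrics conformal to $g$, and arbitrarily $C^\infty$-close to $g$, for which $x$ is a hyperbolic closed geodesic with a transverse homoclinic orbit.
\end{thm}

The orbits of energy $e>\max U$ of the Lagrangian $\frac12|v|^2-U(q)$ are reparametrized geodesics of the Jacobi metric $2(e-U)g$. A conformal change of this metric amounts to a change of $U$, so that theorem~\ref{t:long} can be restated as follows.

\begin{cor}[Lagrangian formulation]
Let $\pi_1(M)$ be finite and $e>\max U$. Every hyperbolic periodic orbit of $\frac12|v|^2-U(q)$ with energy $e$ and sufficiently large minimal period has a transverse homoclinic orbit after an arbitrarily $C^\infty$-small perturbation of the potential $U$. \hfill$\qed$
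\end{cor}

The idea of the proof is the following. Let $x$ be a hyperbolic closed geodesic, and consider the metrics $g_s=(1+sV)g$, where $V\geq0$ vanishes exactly on $x$. The derivative of the energy of a loop with respect to $s$ measures the time that the loop spends away from $x$. Long closed geodesics for which this time is positive and bounded converge to homoclinic orbits, or to cycles between $x$ and its reverse. We treat $s$ as an additional variable, and build a functional whose critical points automatically satisfy such a bound. If no homoclinic orbit or cycle appears for small $s$, this functional has no critical points near the level of a high iterate of $x$, other than iterates of $x$. When $x$ is long, we thus obtain a critical value surrounded by a wide gap.

We then show that the topology of the loop space forbids such a gap. As in the homological vanishing theorem of \cite{BK,Maz}, the point is that a detour can be inserted in a very long loop at bounded cost. Here, however, the detours must be inserted along an unstable disc whose dimension tends to infinity, and in general there is no continuous choice of detours over $M$. We get around this by using independent homotopy classes over the members of an open cover of $M$, together with a Mayer--Vietoris argument. Rational homotopy theory supplies the classes.

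Several ingredients have precedents. Homoclinic orbits were obtained as limits of long periodic orbits by Rabinowitz \cite{Rab}, and by minimization in \cite{BR,CM}. Our additional variable is a form of Struwe's monotonicity argument \cite{St}, see also \cite{Se} for homoclinic orbits and \cite{Ir} for generic dynamics. The insertion of spheres into iterates of a minimal closed geodesic goes back to Bangert and Hingston \cite{BH}. The argument of section~\ref{s:gap} is close in spirit to the vanishing of loop space homology with twisted coefficients in \cite{AFO}.

\subsection{Organization of the paper}
Section~\ref{s:prel} contains the notation and the known results that we use. In section~\ref{s:extended} we introduce the functional with the additional variable and determine its critical points. In section~\ref{s:gap} we rule out wide gaps around its critical values on simply connected manifolds. Section~\ref{s:zero}, which does not depend on section~\ref{s:gap}, deals with closed geodesics of index zero. The results stated above are proved in section~\ref{s:proofs}.

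\section{Preliminaries}\label{s:prel}

\subsection{The free loop space}
Fix a metric $g$. For $T\geq2$ we consider the \textbf{free loop space} $\Lambda_T=W^{1,2}(\R/T\Z;M)$, with the complete Hilbert-Riemannian metric
\[ \|\xi\|^2=\int_0^T\big(|\xi|^2+|\nabla_t\xi|^2\big)\,\diff t. \]
We do not divide by the period, so that
\begin{equation}\label{e:sup}
\max_t|\xi(t)|\leq\sqrt2\,\|\xi\|
\end{equation}
for all $T$. The \textbf{energy} $E(\gamma)=\frac12\int_0^T|\dot\gamma|^2\diff t$ is smooth and satisfies the Palais--Smale condition \cite{Kl}.

Closed geodesics are parametrized by arc-length. We write $x^k$ for the $k$-fold iterate of $x$, and $\bar x$ for its reverse. If $x$ is hyperbolic, the time shifts of $x^k$ form a nondegenerate critical circle of the energy, and the Morse indices satisfy $\ind(x^k)=k\,\ind(x)$, see \cite{Bo,Kl}.

Given $\gamma\in\Lambda_T$ and a loop $\kappa:[0,1]\to M$ based at $\gamma(0)$, let $\kappa*\gamma\in\Lambda_T$ be the loop that follows $\kappa$ on $[0,1]$ and then $\gamma$, affinely reparametrized, on $[1,T]$. Then
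\begin{equation}\label{e:insert}
E(\kappa*\gamma)=E(\gamma)+E(\kappa)+\frac{E(\gamma)}{T-1}.
\end{equation}
If $\kappa$ is constant, by \textbf{shortening the pause} from $[0,1]$ to $\{0\}$ we deform $\kappa*\gamma$ to $\gamma$. This deformation is continuous in $\gamma$ and does not increase the energy.

We will also need the estimate behind the homological vanishing theorem.

\begin{lem}[Bangert, see {\cite{Ba,BK} and \cite[section~5]{Maz}}]\label{l:Bangert}
For each path $\theta:[0,1]\to\Lambda_T$ there is a constant $C(\theta)$ such that, for every $j\geq1$, the path $u\mapsto\theta(u)^j\in\Lambda_{jT}$ is homotopic with fixed endpoints to a path along which
\[ E\leq j\max\{E(\theta(0)),E(\theta(1))\}+C(\theta). \]
\end{lem}

\subsection{Closed geodesics of generic metrics}
We use three known results.
\begin{itemize}
\item[\textbf{(G1)}] (Klingenberg--Takens \cite{KT}, Anosov \cite{An}.) For a residual set of metrics, the linearized Poincar\'e map of every closed geodesic has simple eigenvalues, none of which is a root of unity. Such a metric has finitely many closed geodesics below any given length.
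\item[\textbf{(G2)}] (Rademacher \cite{Rad}.) If $M$ is simply connected, there is a residual set of metrics with infinitely many closed geodesics.
\item[\textbf{(G3)}] (Contreras \cite[theorem~C]{Co}.) For each $k\geq4$ there is a residual set of $C^k$ metrics in which every metric with a non-hyperbolic closed geodesic has a horseshoe.
\end{itemize}
A simple eigenvalue of a symplectic matrix cannot leave the unit circle under small perturbations, and horseshoes survive the smoothing of a $C^k$ metric. Hence \textbf{(G3)} has the following consequence.

\begin{lem}\label{l:elliptic}
A metric as in \textnormal{\textbf{(G1)}} with a non-hyperbolic closed geodesic is a $C^\infty$ limit of smooth metrics that have a horseshoe. \hfill$\qed$
\end{lem}

\subsection{Connections and cycles}
Let $x$ be a hyperbolic closed geodesic. A \textbf{connection} is a unit speed geodesic $\zeta:\R\to M$, not contained in the image of $x$, whose orbit in the unit tangent bundle is asymptotic to that of $x$ or $\bar x$ in the past, and to that of $x$ or $\bar x$ in the future. We say that $x$ \textbf{has a cycle} when there is a connection from $x$ to $x$, or when there are both a connection from $x$ to $\bar x$ and one from $\bar x$ to $x$. Notice that the reverse of a connection from $\bar x$ to $\bar x$ goes from $x$ to $x$.

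The next statement is well known, compare \cite{Do,CP}. We include a proof in order to see that conformal perturbations suffice.

\begin{lem}\label{l:transverse}
If $x$ has a cycle, there are metrics conformal to $g$, equal to $g$ near $x$ and arbitrarily $C^\infty$-close to $g$, for which $x$ has a transverse homoclinic orbit.
\end{lem}

\begin{proof}
Let $\zeta$ be one of the one or two connections of the cycle. A connection spends only a bounded time interval outside any neighborhood of $x$, and compact geodesic arcs with no common subarc meet in finitely many points. Hence there is a small ball around some point $\zeta(t_0)$ that is away from $x$ and from the other connection, and meets $\zeta$ in a single arc. Choose a function $W\geq0$, supported in this ball, that vanishes on $\zeta$ and has positive definite normal Hessian at $\zeta(t_0)$.

For the metric $(1+\epsilon W)g$ the curve $\zeta$ is still a connection. Its normal Jacobi equation is
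\[ J''+RJ=\epsilon BJ, \]
where $R$ is the curvature operator of $g$ and $B=\frac12\mathrm{Hess}\,W\geq0$. The connection is transverse if and only if no nonzero solution decays at both ends. Suppose that there are such solutions $J_i$ for a sequence $\epsilon_i\to0$ of positive numbers. We normalize their initial data at $t_0$. Outside the support of $B$ the equation does not depend on $\epsilon$, so that a subsequence converges to a nonzero solution $J$ for $\epsilon=0$ that decays at both ends. Integration by parts gives $\epsilon_i\int\langle BJ_i,J\rangle\,\diff t=0$, and thus $\int\langle BJ,J\rangle\,\diff t=0$. Then $J$ vanishes near $t_0$, which is impossible.

We can therefore make all the connections of the cycle transverse. By the inclination lemma \cite{KH}, $x$ then has a transverse homoclinic orbit.
\end{proof}

\section{The energy with a variable conformal factor}\label{s:extended}

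Let $x$ be a hyperbolic closed geodesic of $g$, of length $\ell$. Choose a smooth function $V:M\to[0,1]$ whose zero set is the image of $x$, and whose first and second derivatives vanish there. For $s\in[0,1]$ we set
\[ g_s=(1+sV)g. \]
Then $x$ is a hyperbolic closed geodesic of every $g_s$, with the same length and index. The energy of $g_s$ on $\Lambda_T$ is
\[ E_s=E+s\tau,\qquad\text{where}\quad \tau(\gamma)=\frac12\int_0^TV(\gamma)|\dot\gamma|^2\,\diff t. \]
Given $\delta\in(0,1]$, we shall study the consequences of the following assumption.
\begin{itemize}
\item[\textbf{(NC)}] There is no $s\in[0,\delta]$ such that $x$ has a cycle with respect to $g_s$.
\end{itemize}
If \textbf{(NC)} fails for every $\delta$, lemma~\ref{l:transverse} provides conformal metrics arbitrarily close to $g$ for which $x$ has a transverse homoclinic orbit.

\subsection{Loops with bounded excursions}
Let $N$ be the closed $r$-neighborhood of the image of $x$. We fix $r>0$ so small that, for every $s\in[0,1]$, the only complete unit speed $g_s$-geodesics contained in $N$ are the time shifts of $x$ and $\bar x$. This is possible: by compactness, for $r$ small such a geodesic is uniformly close to $x$ or to $\bar x$ in the tangent bundle, and a hyperbolic orbit is an isolated invariant set, uniformly in $s$. If $x$ is embedded, we also require that $N$ is a tubular neighborhood.

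If $\zeta$ is a unit speed $g_s$-geodesic with $\int_\R V(\zeta)\,\diff t<\infty$, the uniformly continuous function $V\circ\zeta$ tends to zero at $\pm\infty$. Therefore
\begin{equation}\label{e:finite}
\text{such a $\zeta$ is a connection, or a time shift of $x$ or $\bar x$.}
\end{equation}

\begin{lem}\label{l:tube}
Assume \textnormal{\textbf{(NC)}}. For each $R>0$ there are $\eta>0$ and $T_0$ such that the following holds. If $T\geq T_0$, $s\in[0,\delta]$ and $\gamma\in\Lambda_T$ satisfy
\[ \tau(\gamma)\leq R,\qquad \int_0^T\big(|\dot\gamma|_{g_s}-1\big)^2\diff t\leq R,\qquad \|\diff E_s(\gamma)\|\leq\eta, \]
then $\gamma$ is contained in $N$.
\end{lem}

\begin{proof}
Otherwise there are $T_i\to\infty$, $s_i\to s$ and loops $\gamma_i\in\Lambda_{T_i}$, not contained in $N$, that satisfy the first two bounds and $\|\diff E_{s_i}(\gamma_i)\|\to0$.

For any sequence of times $t_i$, the curves $\gamma_i(t_i+\cdot)$ have bounded energy on compact intervals. A subsequence converges to a curve $\zeta:\R\to M$, locally uniformly and weakly in $W^{1,2}_{\mathrm{loc}}$. The convergence is strong, as in the usual proof of the Palais--Smale condition. Indeed, in a chart, evaluate $\diff E_{s_i}$ on the bounded sequence $\chi\cdot(\gamma_i(t_i+\cdot)-\zeta)$, where $\chi\geq0$ is a cut-off function of time. This gives $\int\chi\,|\dot\gamma_i(t_i+\cdot)-\dot\zeta|^2\diff t\to0$. Hence $\zeta$ is a $g_s$-geodesic. By the second bound its constant speed is $1$, and by the first one \eqref{e:finite} applies to it.

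If $\gamma_i(t_i)\notin N$, then $\zeta$ is a connection, and $\int_{-1}^1V(\zeta)\,\diff t$ is larger than a positive constant that depends only on $N$ and $V$. Since $\tau(\gamma_i)\leq R$, there is a largest $p\geq1$ for which, along some subsequence, one can find times
\[ t_i^1<\dots<t_i^p<t_i^{p+1}=t_i^1+T_i \]
with $\gamma_i(t_i^j)\notin N$ and $t_i^{j+1}-t_i^j\to\infty$. By maximality, there is $b>0$ such that $\gamma_i(t)\in N$ whenever $t_i^j+b\leq t\leq t_i^{j+1}-b$. We may assume that $\gamma_i(t_i^j+\cdot)$ converges to a connection $\zeta_j$, where $\zeta_{p+1}=\zeta_1$.

We claim that $\zeta_j$ ends at the orbit at which $\zeta_{j+1}$ starts. Suppose, for instance, that $\zeta_j$ ends at $x$ and $\zeta_{j+1}$ starts at $\bar x$. Let $2c>0$ be the $C^0$ distance between the compact sets of arcs $\{x(t+\cdot)|_{[0,1]}\}$ and $\{\bar x(t+\cdot)|_{[0,1]}\}$. By the intermediate value theorem there are $t_i\in(t_i^j,t_i^{j+1})$, at diverging distance from both endpoints, such that $\gamma_i(t_i+\cdot)|_{[0,1]}$ has distance $c$ from the first set. A limit of $\gamma_i(t_i+\cdot)$ is then a geodesic contained in $N$ that is not a shift of $x$ or $\bar x$. This contradicts the choice of $N$, and proves the claim.

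The closed chain $\zeta_1,\dots,\zeta_p$ yields a cycle, against \textbf{(NC)}.
\end{proof}

\subsection{The extended functional}
Given $D>0$, we choose smooth functions $\sigma:\R\to[0,\delta]$ and $\psi:\R\to\R$ with the following properties:
\begin{itemize}
\item $\sigma'\geq0$ everywhere, and $\sigma'>0$ on $[-2,1]$;
\item $\psi$ has exactly two critical points, a nondegenerate local maximum $\psi(-1)=D$ and a nondegenerate local minimum $\psi(0)=0$;
\item $\sigma'=0$ and $\psi'=1$ outside $[-3,2]$, and $\psi(-3)\geq0$.
\end{itemize}
These functions do not depend on $T$. The \textbf{extended functional} is
\[ F:\R\times\Lambda_T\to\R,\qquad F(y,\gamma)=E_{\sigma(y)}(\gamma)-\frac T2+\psi(y). \]
Its partial derivative is $\partial_yF=\sigma'(y)\tau(\gamma)+\psi'(y)$. The first summand is non-negative, and the second one is positive and bounded away from zero outside $[-2,1]$. Hence there are $\eta_0,R_0>0$, independent of $T$, such that
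\begin{equation}\label{e:multiplier}
|\partial_yF(y,\gamma)|\leq\eta_0\quad\Longrightarrow\quad y\in[-2,1]\ \text{ and }\ \tau(\gamma)\leq R_0.
\end{equation}
In particular, $F$ inherits the Palais--Smale condition from the functionals $E_s$. By \textbf{the flow} we will mean the complete flow of $-\nabla F/\sqrt{1+\|\nabla F\|^2}$.

\begin{prop}\label{p:critical}
Assume \textnormal{\textbf{(NC)}}, fix $D$, and let $T=k\ell$ with $k$ a sufficiently large integer. If $(y,\gamma)$ is a critical point of $F$ with $|F(y,\gamma)|\leq D$, then $y\in\{-1,0\}$, and $\gamma$ is a constant speed parametrization of $x^j$ or $\bar x^j$ for some $j\geq1$. The point lies on a nondegenerate critical circle, and
\begin{equation}\label{e:value}
F(y,\gamma)=\psi(y)+\ell\,\frac{j^2-k^2}{2k}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{e:multiplier} we have $y\in[-2,1]$ and $\tau(\gamma)\leq R_0$. The loop $\gamma$ is a $g_{\sigma(y)}$-geodesic, whose speed $v$ satisfies
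\[ T(v-1)^2\leq T|v^2-1|\leq 2D+2\max_{[-2,1]}\psi. \]
For $k$ large, $v\neq0$ and lemma~\ref{l:tube} shows that $\gamma$ is contained in $N$. Hence $\gamma$ parametrizes $x^j$ or $\bar x^j$ with speed $j/k$, which gives \eqref{e:value}. Since $\tau(\gamma)=0$, we have $\psi'(y)=0$. Finally, $\diff\tau(\gamma)=0$, so that the Hessian of $F$ is the direct sum of $\psi''(y)$ and of the Hessian of $E_{\sigma(y)}$.
\end{proof}

Conversely, if $\gamma$ is such a parametrization, then $(0,\gamma)$ and $(-1,\gamma)$ are critical points, and the line $\R\times\{\gamma\}$ is invariant under the flow.

\section{Absence of isolated critical values}\label{s:gap}

In this section $M$ is simply connected, and cohomology has real coefficients. We do not use the closed geodesic $x$, and $V:M\to[0,1]$ may be any smooth function.

\subsection{Families of detours}
We denote by $*$ the base point of a sphere.

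\begin{lem}\label{l:detours}
There are an integer $m\geq1$, an open cover $U_0,\dots,U_\nu$ of $M$, classes $a_0,\dots,a_\nu\in\pi_{m+1}(M)$ that are linearly independent over $\Q$, and smooth maps
\[ \phi_j:\overline U_j\times S^{m+1}\to M \]
such that $\phi_j(q,*)=q$ and $\phi_j(q,\cdot)$ represents $a_j$ for every $q\in\overline U_j$.
\end{lem}

\begin{proof}
By the dichotomy of rational homotopy theory \cite[section~33]{FHT}, either $\pi_*(M)\otimes\Q$ is finite dimensional, or the ranks of the groups $\pi_i(M)$ are unbounded.

In the second case, cover $M$ by the interiors of closed balls $\overline U_0,\dots,\overline U_\nu$, and choose $m$ such that $\pi_{m+1}(M)$ has rank greater than $\nu$. The maps $\phi_j$ exist because the balls are contractible.

In the first case we take $\nu=0$ and $U_0=M$. Since $M$ has non-trivial rational homology, there is a largest $m\geq1$ such that $\pi_{m+1}(M)$ is infinite. The evaluation fibration gives an exact sequence
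\[ \pi_{m+1}(\Map(M,M),\mathrm{id})\to\pi_{m+1}(M)\to\pi_m(\Map_*(M,M),\mathrm{id}). \]
Up to homotopy, $M$ is obtained from a point by attaching finitely many cells of dimensions $i\geq2$, and the groups $\pi_{m+i}(M)$ are finite. By induction on the cells, the last group in the sequence is finite. Hence some element $a_0\in\pi_{m+1}(M)$ of infinite order lifts to the first group. After smoothing, a lift gives $\phi_0$.
\end{proof}

Let $O\subset S^m$ be the open hemisphere centered at $*$. Choose a smooth map $c:S^m\times[0,1]\to S^{m+1}$ of degree one that sends $(O\times[0,1])\cup(S^m\times\{0,1\})$ to $*$. The \textbf{detour} $\kappa_j(q,v)$ is the loop based at $q$ given by
\[ \kappa_j(q,v)(t)=\phi_j(q,c(v,t)),\qquad q\in U_j,\ v\in S^m. \]
It is constant for $v\in O$, and for such $v$ we extend it by constant loops to all $q\in M$.

Put $Q=(S^m)^{\nu+1}$. Given $q\in M$ and $v=(v_0,\dots,v_\nu)\in Q$ such that all the detours $\kappa_j(q,v_j)$ are defined, let $\kappa(q,v):[0,1]\to M$ be their concatenation, in which each of them takes the same time. For a metric $g_*$ on $M$, we define
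\begin{equation}\label{e:C}
C=2+\sup_{q,v}\,\{\text{energy of $\kappa(q,v)$ with respect to $2g_*$}\}<\infty.
\end{equation}

\subsection{A Mayer--Vietoris lemma}
Let $P=\R^\mu$, where $\mu\geq0$, and let $P_0,\dots,P_\nu$ be an open cover of $P$. Consider the open subset of $P\times Q$ given by
\begin{equation}\label{e:Y}
Y=\{(p,v)\ |\ \text{for each $j$, either $p\in P_j$ or $v_j\in O$}\}.
\end{equation}
Fix an $m$-form of integral $1$ on $S^m$ with compact support in $O$. We denote by $z_j$ its pull-back under $(p,v)\mapsto v_j$.

\begin{lem}\label{l:MV}
Let $\vartheta$ be a closed $\mu$-form on $Y$, supported in an open set $S\subset Y\cap\{|p|<1\}$. If $z_0,\dots,z_\nu$ are exact on $S$, then
\[ \int_{P\times\{(*,\dots,*)\}}\vartheta=0. \]
\end{lem}

\begin{proof}
Choose forms $\beta_j$ on $S$ with $\diff\beta_j=(-1)^{jm}z_j$. For $J\subseteq\{0,\dots,\nu\}$ we set $P_J=\bigcap_{j\in J}P_j$, with $P_\varnothing=P$, and
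\[ \omega_J=\omega_{J,0}\wedge\dots\wedge\omega_{J,\nu}\wedge\vartheta,\qquad
\omega_{J,j}=\begin{cases}\beta_j,& j\in J,\\ z_j,& j\notin J.\end{cases} \]
The form $\omega_J$ extends by zero from $S$ to $Y$. On its support, $v_j$ stays in a compact subset of $O$ for each $j\notin J$. Therefore it further extends by zero to all of $P_J\times Q$. Let $\alpha_J$ be its integral along the fibers $Q$. This is a form of degree $\mu-|J|$ on $P_J$ that vanishes where $|p|\geq1$. Integration along $Q$ commutes with $\diff$, so that
\begin{equation}\label{e:Cech}
\diff\alpha_J=\sum_{j\in J}(-1)^{\#\{i\in J\,|\,i<j\}}\,\alpha_{J\setminus\{j\}}\qquad\text{on }P_J.
\end{equation}
Write $\alpha^i=(\alpha_J)_{|J|=i}$, and let $\check\delta$ be the \v Cech differential. Then \eqref{e:Cech} reads $\diff\alpha^i=\check\delta\alpha^{i-1}$ for $i=1,\dots,\nu+1$.

The augmented \v Cech complex of the forms that vanish where $|p|\geq1$ is exact, by the usual partition of unity argument \cite[section~8]{BT}. In top degree we get $\alpha^{\nu+1}=\check\delta\lambda^\nu$. If $\alpha^i-\diff\lambda^i=\check\delta\lambda^{i-1}$, where $\lambda^{\nu+1}=0$, then $\check\delta(\alpha^{i-1}-\diff\lambda^{i-1})=0$. By descending induction we arrive at $\alpha_\varnothing=\diff\lambda^0$, where $\lambda^0$ has compact support in $P$. Hence $\int_P\alpha_\varnothing=0$.

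Up to sign, $\int_P\alpha_\varnothing$ is the average of $\int_{P\times\{v\}}\vartheta$ over $v\in O^{\nu+1}$, with respect to $z_0\wedge\dots\wedge z_\nu$. By Stokes' theorem, the latter integral does not depend on $v\in O^{\nu+1}$.
\end{proof}

\subsection{Application to the extended functional}
In the next statement it is essential that $C$ is independent of $T$, of $D$, and of the Morse index of the critical circle.

\begin{thm}\label{t:gap}
Let $g\leq g_*$, let $C$ be as in \eqref{e:C}, and let $T\geq2C+2$. Assume that $F^{-1}(0)$ contains a nondegenerate critical circle $\{(0,\gamma(t+\cdot))\,|\,t\in\R\}$ with orientable negative bundle. Then $F$ has a nonzero critical value in $[-C,C]$.
\end{thm}

\begin{proof}
Suppose not. Let $\mu$ be the index of the circle. By the Morse--Bott lemma, for some small $\epsilon\in(0,1)$ the circle has a tubular neighborhood
\[ \mathcal N=\{|\xi_+|^2<2\epsilon,\ |\xi_-|^2<2\epsilon\} \]
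on which $F=|\xi_+|^2-|\xi_-|^2$. Here $\xi_+$ and $\xi_-$ vary in the positive and negative bundles. The set $Z=\{\xi_-=0,\ |\xi_+|^2\leq\epsilon\}$ is closed in the sublevel $X=\{F\leq\epsilon\}$, and $F\geq0$ on $Z$. By excision, the Thom class of the negative bundle defines a class
\[ \Theta\in H^\mu(X,X\setminus Z). \]

\emph{Step 1: the unstable disc.} Take the disc $\{\xi_+=0,\ |\xi_-|^2\leq\epsilon\}$ over one point of the circle, and extend it by following the flow from its boundary down to the level $-C$. We obtain a continuous map
\[ f:P=\R^\mu\to\{-C\leq F\leq0\},\qquad f(p)=(y_p,\gamma_p), \]
such that $F\circ f=-C$ on $\{|p|\geq1\}$, and $f^*\Theta$ evaluates to $\pm1$ on the fundamental class of $(P,\{|p|\geq1\})$.

In the region $y\leq-3$ we have $\|\nabla F\|\geq1$, so that along the flow $F$ decreases at least as fast as $y$. Hence $y_p\geq-3-C$ and $\psi(y_p)\geq-C$. This gives
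\begin{equation}\label{e:disc}
E_{\sigma(y_p)}(\gamma_p)\leq T/2+C\leq T-1.
\end{equation}

\emph{Step 2: insertion of the detours.} Let $P_j=\{p\,|\,\gamma_p(0)\in U_j\}$, and let $Y$ be as in \eqref{e:Y}. We define a continuous map
\[ \Psi:Y\to\R\times\Lambda_T,\qquad \Psi(p,v)=\big(y_p,\ \kappa(\gamma_p(0),v)*\gamma_p\big). \]
Since $g_s\leq2g_*$, equations \eqref{e:insert}, \eqref{e:C} and \eqref{e:disc} imply
\[ F(\Psi(p,v))\leq F(f(p))+C-1. \]
Thus $F\circ\Psi<C$ everywhere, and $F\circ\Psi<0$ where $|p|\geq1$. Shortening the pause gives a homotopy from $\Psi(\cdot,(*,\dots,*))$ to $f$, along which both inequalities are preserved.

Let $\Psi':Y\to X$ be the composition of $\Psi$ with the deformation retraction of $\{F\leq C\}$ onto $X$ along the flow. The closed set $(\Psi')^{-1}(Z)$ is contained in the open set
\[ S=(\Psi')^{-1}(\mathcal N)\cap\{|p|<1\}. \]
We can therefore represent $(\Psi')^*\Theta$ by a closed $\mu$-form $\vartheta$ on $Y$ that is supported in $S$. By the above homotopy,
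\begin{equation}\label{e:one}
\int_{P\times\{(*,\dots,*)\}}\vartheta=\pm1.
\end{equation}

\emph{Step 3: the forms $z_j$ are exact on $S$.} Let $\Omega$ be the space of continuous loops in $M$ based at a point $q_0$. Since $P$ is contractible, there are paths $w_p$ from $q_0$ to $\gamma_p(0)$ that depend continuously on $p$. We set $Y_j=(P_j\times S^m)\cup(P\times O)$ and
\[ K_j:Y_j\to\Omega,\qquad K_j(p,v_j)=w_p\cdot\kappa_j(\gamma_p(0),v_j)\cdot w_p^{-1}. \]
The family $w_p\cdot\gamma_p\cdot w_p^{-1}$ is null-homotopic in $\Omega$. Hence, as a family of free loops, the second component of $\Psi$ is homotopic to the product
\[ K=K_0\cdot\ldots\cdot K_\nu:Y\to\Omega. \]

By the Cartan--Serre theorem \cite[section~16]{FHT}, the Hurewicz homomorphism $\pi_m(\Omega)\otimes\Q\to H_m(\Omega;\Q)$ is injective. Viewing $a_0,\dots,a_\nu$ as elements of $\pi_m(\Omega)$, we thus find $u_0,\dots,u_\nu\in H^m(\Omega)$ such that $u_i(a_j)$ is $1$ for $i=j$ and $0$ otherwise. For $n>0$, excision gives
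\[ H^n(Y_j)\cong H^n(Y_j,P\times O)\cong H^n(P_j\times S^m,P_j\times O)\cong H^{n-m}(P_j). \]
So $H^n(Y_j)=0$ for $0<n<m$, and a class of degree $m$ is determined by its values on the spheres $\{p\}\times S^m$ with $p\in P_j$. It follows that $K_j^*u_j=[z_j]$, and that $K_j^*u_i=0$ for $i\neq j$. The pull-back of $u_i$ under the multiplication $\Omega^{\nu+1}\to\Omega$ is the sum of the copies of $u_i$ on the factors, plus products of classes of degrees strictly between $0$ and $m$. These products pull back to zero on $Y$. We conclude that
\[ K^*u_j=[z_j]\in H^m(Y),\qquad j=0,\dots,\nu. \]

Now, $\Psi'$ maps $S$ into $\mathcal N$, which deformation retracts onto the critical circle. This circle is null-homotopic in the free loop space: a contraction of $\gamma$ contracts all its time shifts at once. Hence $K|_S$ is null-homotopic as a family of free loops. If $h:S\to\Omega$ is the track of the base point during a homotopy to the constant loop $q_0$, then $K|_S$ is homotopic within $\Omega$ to $h\cdot h^{-1}$, which is null-homotopic. Therefore $[z_j]=K^*u_j$ vanishes on $S$.

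Lemma~\ref{l:MV} now contradicts \eqref{e:one}.
\end{proof}

\section{Closed geodesics of index zero}\label{s:zero}

We return to the setting of section~\ref{s:extended}, on an arbitrary closed manifold $M$. Throughout this section we assume that the hyperbolic closed geodesic $x$ has index zero and satisfies \textbf{(NC)}. We shall see that this is a strong restriction on $M$.

For $T=k\ell$, let $\mathcal O_k$ be the critical circle of $F$ through $(0,x^k)$. We denote by $\mathcal B_k$ the connected component of $\{F<D\}$ that contains it.

\begin{lem}\label{l:basin}
Fix $D$. For all large $k$, every flow line in $\mathcal B_k$ converges to $\mathcal O_k$. In particular $F\geq0$ on $\mathcal B_k$, and the flow brings each compact subset of $\mathcal B_k$ into any given neighborhood of $\mathcal O_k$.
\end{lem}

\begin{proof}
All the iterates of $x$ have index zero. Hence the circles of proposition~\ref{p:critical} are attracting when $y=0$, and have index one when $y=-1$. Let $\mathcal A$ be the basin of attraction of $\mathcal O_k$. It is open, and its closure $\overline{\mathcal A}$ is an invariant set on which $F\geq0$. It suffices to show that every point of $\overline{\mathcal A}\cap\{F<D\}$ belongs to $\mathcal A$.

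By the Palais--Smale condition, the flow line of such a point accumulates at a critical point $(y,\gamma)\in\overline{\mathcal A}$ with $0\leq F(y,\gamma)<D$. If $y=0$, the open basin of its circle meets $\mathcal A$. The circle is then $\mathcal O_k$, and we are done.

If $y=-1$, then $j<k$ in \eqref{e:value}. The flow lines of $\mathcal A$ that pass close to $(-1,\gamma)$ must leave a fixed neighborhood of its circle, and they do so close to the unstable manifold. Hence $\overline{\mathcal A}$ contains a non-constant flow line issuing from that circle. Such a flow line is $(-\infty,-1)\times\{\gamma'\}$ or $(-1,0)\times\{\gamma'\}$, where $\gamma'$ is a time shift of $\gamma$. Both of them enter $\{F<0\}$, the second one because $j<k$. This is impossible.
\end{proof}

\begin{prop}\label{p:zero}
Let $\alpha\in\pi_1(M,x(0))$ be the class of $x$. Under the above assumptions, the following hold.
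\begin{itemize}
\item[(i)] Every iterate of $x$ is a shortest loop in its free homotopy class. In particular, $\alpha$ has infinite order.
\item[(ii)] For each $n\geq1$, the centralizer of $\alpha^n$ is generated by $\alpha$.
\item[(iii)] If $x$ is embedded, then $M$ is aspherical.
\item[(iv)] If $M$ is aspherical, then $\pi_1(M)$ is not word-hyperbolic.
\end{itemize}
\end{prop}

\begin{proof}
(i) Otherwise there are $n$ with $n\ell\geq2$ and a path $\theta$ in $\Lambda_{n\ell}$ from $x^n$ to a loop of smaller energy. After decreasing $\delta$, which preserves \textbf{(NC)}, we have $E_\delta(\theta(1))<n\ell/2$. We apply lemma~\ref{l:Bangert} to the metric $g_\delta$, and choose $D>C(\theta)$. For $k=jn$ we obtain a path in $\{F<D\}$ from $(0,x^k)$ to $(0,\theta(1)^j)$. At its endpoint $F<0$, which contradicts lemma~\ref{l:basin} for $j$ large.

(ii) Passing to a multiple of $n$, we may assume that $n\ell\geq2$. An element $h$ that commutes with $\alpha^n$ is the track of the base point along a closed path $\theta$ in $\Lambda_{n\ell}$ based at $x^n$. As before, lemma~\ref{l:Bangert} gives a closed path in $\mathcal B_k$, based at $(0,x^k)$, whose track is $h$. By lemma~\ref{l:basin}, this path is homotopic with fixed endpoints to a path in $\mathcal O_k$. Hence $h$ is a power of $\alpha$.

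(iii) Let $\widetilde M$ be the universal cover, and let $A:\R\to\widetilde M$ be the lift of $x$ that is translated by $\alpha$. Suppose that $\widetilde M$ is not contractible. By the Hurewicz theorem, for some $m\geq1$ there is a smooth map $a:(S^{m+1},*)\to(\widetilde M,A(0))$ that is nonzero in integral homology. As in section~\ref{s:gap}, its projection to $M$ defines detours $\kappa(v)$ based at $x(0)$, where $v\in S^m$. Consider the family
\[ \Gamma_k:S^m\to\R\times\Lambda_T,\qquad\Gamma_k(v)=(0,\kappa(v)*x^k). \]
By \eqref{e:insert} we can choose $D$, independent of $k$, such that $F\circ\Gamma_k<D$. Shortening the pause in $\Gamma_k(*)$, we see that the family lies in $\mathcal B_k$. For $k$ large, the flow deforms it to a family of loops contained in $N$. We lift the loops of this deformation continuously to curves $\tilde\gamma:\R\to\widetilde M$ with $\tilde\gamma(t+T)=\alpha^k\tilde\gamma(t)$, starting with the lifts that satisfy $\tilde\gamma(0)=A(0)$.

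\emph{Claim: all these curves lie within a distance of $A$ that is independent of $k$.}

By (i), every loop homotopic to $x^k$ has $g_s$-length at least $T$, and thus energy at least $T/2$. Therefore $y>-1$ and $\psi(y)\geq0$ on $\mathcal B_k$. For $(y,\gamma)\in\mathcal B_k$ and $s=\sigma(y)$ we get
\[ \int_0^T\big(|\dot\gamma|_{g_s}-1\big)^2\diff t\leq 2E_s(\gamma)-T<2D. \]
By \eqref{e:multiplier} and lemma~\ref{l:tube}, there is $\eta>0$ such that, for all large $k$, we have $\|\nabla F\|\geq\eta$ at the points of $\mathcal B_k$ whose loop is not contained in $N$. The part of a flow line that consists of such points has length at most $D/\eta$. By \eqref{e:sup}, during this part each point of the loop travels a total distance of at most $\rho=\sqrt2D/\eta$.

The preimage of $N$ in $\widetilde M$ is a disjoint union of tubes around the lifts of $x$, at mutual distance at least some $b>0$. If a curve $\tilde\gamma$ lies in one of the tubes, then $\alpha^k$ translates the axis of that tube, and so $\tilde\gamma$ has Hausdorff distance at most $r$ from the axis. Along a flow line, $\tilde\gamma$ can pass from one tube to a different one at most $\rho/b$ times, and the axes of consecutive tubes have Hausdorff distance at most $\rho+2r$. At every moment, $\tilde\gamma$ lies within $\rho$ of its initial position or of the last tube that contained it. Since the initial curves lie at bounded distance from $A$, the claim follows.

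By the claim, there is an $\alpha$-invariant subcomplex $W$ of a triangulation of $\widetilde M$, independent of $k$ and with $W/\langle\alpha\rangle$ finite, that contains the $2r$-neighborhoods of all the lifted curves. The family $\Gamma_k$ defines a map
\[ S^m\times\R/T\Z\to W/\langle\alpha^k\rangle, \]
whose fundamental class is, up to sign, the image of the nonzero class $a\in H:=H_{m+1}(W;\Z)$. The flow deforms this map into the quotient of a tube, which has the homotopy type of a circle. Hence the image of $a$ is zero. By the Wang exact sequence
\[ H\xrightarrow{\ \alpha^k-1\ }H\longrightarrow H_{m+1}(W/\langle\alpha^k\rangle;\Z), \]
we have $a\in(\alpha^k-1)H$ for all large $k$.

On the other hand, $H$ is a finitely generated module over the Noetherian ring $\Z[\alpha^{\pm1}]$. Let $\mathfrak m$ be a maximal ideal containing the annihilator of $a$. By Krull's intersection theorem, $a$ is nonzero in $H/\mathfrak m^iH$ for some $i$. This module is finite, because $\Z[\alpha^{\pm1}]/\mathfrak m$ is a finite field. Hence $\alpha^k$ acts trivially on it for infinitely many $k$. For these $k$ we have $a\notin(\alpha^k-1)H$, a contradiction.

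(iv) Suppose that $\pi_1(M)$ is word-hyperbolic. It is torsion-free and not cyclic, since $M$ is aspherical of dimension at least two. We use standard facts on such groups, see \cite{BrH}. Let $G$ be the maximal cyclic subgroup containing $\alpha$, and let $A$ be as above. Two lifts $h_1A$ and $h_2A$ have the same ordered pair of endpoints at infinity if $h_1^{-1}h_2\in G$, and no common endpoint otherwise.

Choose $h\notin G$. By (i), $A$ and $hA$ are distance-minimizing lines. As $t\to\infty$, the $g$-distance from $A(-t)$ to $hA(t)$ is at least $2t-O(1)$, by Gromov hyperbolicity. Their $g_\delta$-distance is at most $2t+O(1)$. Hence the integral of $V$ along a $g_\delta$-shortest segment between these points stays bounded. These segments are uniform quasi-geodesics for $g$, so a subsequence of them converges to a $g_\delta$-geodesic $\zeta$ from $A(-\infty)$ to $hA(+\infty)$. The statement \eqref{e:finite} applies to the projection of $\zeta$. In view of its endpoints, $\zeta$ is not a lift of $x$ or $\bar x$, and it is not asymptotic to a lift of $\bar x$ at either end. It thus projects to a connection from $x$ to $x$, against \textbf{(NC)}.
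\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of theorem~\ref{t:long}]
Let $C$ be the constant \eqref{e:C} for the closed simply connected manifold $\widetilde M$ with the lift of $g_*$, and set
\[ \ell_*=4C+2. \]
Let $x$ be a hyperbolic closed geodesic of $g\leq g_*$, of length $\ell>\ell_*$. By lemma~\ref{l:transverse}, it is enough to show that \textbf{(NC)} fails for every $\delta$. Suppose that it holds for some $\delta$.

We take $D=C+1$ and $T=k\ell$, where $k$ is a large odd multiple of the order of $x$ in $\pi_1(M)$. Consider the extended functional of $\widetilde M$ defined by the lifts of $g$ and $V$. It is the pull-back of the extended functional of $M$ under a finite covering, so that its critical values in $[-D,D]$ are of the form \eqref{e:value}. For $j=k$ these values are $0$ and $C+1$. For $j\neq k$ we have
\[ \Big|\ell\,\frac{j^2-k^2}{2k}\Big|\geq\frac\ell2>2C+1, \]
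while $\psi(y)\in\{0,C+1\}$. Hence $0$ is the only critical value in $[-C,C]$.

The level $0$ contains the nondegenerate critical circle of a lift of $x^k$. This lift is an odd iterate of a prime closed geodesic of $\widetilde M$. The negative bundle of the circle is therefore associated to a representation of a cyclic group of odd order, and so it is orientable. This contradicts theorem~\ref{t:gap}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:Poincare}]
The space of metrics is covered by countably many open sets of the form $\mathcal U=\{g<g_*\}$. It suffices to find a residual subset of each of them. Let $\ell_*$ be given by theorem~\ref{t:long}. For an integer $L$, consider the metrics in $\mathcal U$ for which every hyperbolic closed geodesic with length in $(\ell_*,L]$ has a transverse homoclinic orbit, and let $\mathcal U_L$ be the interior of this set.

We claim that $\mathcal U_L$ is dense in $\mathcal U$. By \textbf{(G1)}, every non-empty open subset of $\mathcal U$ contains a non-empty open set $\mathcal V$ on which all closed geodesics of length at most $L$ are among the continuations of finitely many nondegenerate ones, $x_1,\dots,x_p$. We consider these in turn. If $x_i$ is hyperbolic and longer than $\ell_*$ for some metric in $\mathcal V$, we use theorem~\ref{t:long} to replace $\mathcal V$ by a non-empty open subset on which $x_i$ has a transverse homoclinic orbit. Otherwise we leave $\mathcal V$ unchanged. After $p$ steps we have $\mathcal V\subseteq\mathcal U_L$, which proves the claim.

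The metrics in $\bigcap_L\mathcal U_L$ that satisfy \textbf{(G1)} form a residual subset of $\mathcal U$. Each of them has only finitely many closed geodesics of length at most $\ell_*$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:horseshoe}]
Only density needs to be proved. It is enough to approximate a metric $g$ as in \textbf{(G1)}, and also as in \textbf{(G2)} when $M$ is simply connected. By lemma~\ref{l:elliptic}, we may assume that all the closed geodesics of $g$ are hyperbolic.

If $M$ is simply connected, $g$ has arbitrarily long closed geodesics, and theorem~\ref{t:long} applies with $g_*=g$.

In the remaining cases we exhibit a closed geodesic $x$ of index zero that violates one of the conclusions of proposition~\ref{p:zero}. Then \textbf{(NC)} fails for every $\delta$, and lemma~\ref{l:transverse} completes the proof.

Assume that $M$ is neither simply connected nor aspherical, and let $x$ be a shortest non-contractible loop. It has index zero. It is embedded, for otherwise it would split into two shorter loops, one of which is non-contractible. Thus $x$ violates (iii). If $M$ is aspherical and $\pi_1(M)$ is word-hyperbolic, the same choice of $x$ violates (iv).

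Finally, assume that $\pi_1(M)$ contains $\Z^2$. A shortest loop in the free homotopy class of a non-trivial element of $\Z^2$ is an iterate $x^n$ of a closed geodesic, and $n\,\ind(x)=\ind(x^n)=0$. The centralizer of the class of $x^n$ contains a copy of $\Z^2$, so that $x$ violates (ii).
\end{proof}

\begin{proof}[Proof of corollary~\ref{c:entropy}]
By theorem~\ref{t:horseshoe} we may assume that $M$ is aspherical, so that $\pi_1(M)$ has exponential or polynomial growth. In the first case, every metric on $M$ has positive topological entropy \cite{Man}. In the second case, $\pi_1(M)$ has a nilpotent subgroup of finite index, by Gromov's theorem \cite{Gr}. This subgroup is torsion-free of cohomological dimension at least two. Hence it contains $\Z^2$, and theorem~\ref{t:horseshoe} applies.
\end{proof}

\end{document}
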